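\documentclass{amsart}
\usepackage{amssymb}
\usepackage{amsmath,amsfonts,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newtheorem{thmA}{Theorem}
\renewcommand{\thethmA}{\Alph{thmA}}
\newtheorem{propA}[thmA]{Proposition}
\newtheorem{corA}[thmA]{Corollary}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Sol}{\mathrm{Sol}}
\newcommand{\diag}{\mathrm{diag}}
\newcommand{\wt}{\widetilde}

\begin{document}

\title{Finite presentability is undecidable for soluble linear groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that no algorithm can decide whether a finite set of upper triangular
matrices over $\F_p(t)$, or over $\Q(t)$, generates a finitely presented group.
The same holds for the pro-$p$ groups generated by such matrices over
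$\F_p[[t]]$. We also construct a soluble linear group that satisfies both the
Bieri--Strebel condition and the second homology condition for finite
presentability, but is not finitely presented.
\end{abstract}

\maketitle

\section{Introduction}

Bridson and Kochloukova proved that the first Betti number is bounded on the
finite index subgroups of a finitely presented nilpotent-by-abelian-by-finite
group, first for discrete groups \cite{BK1} and then for pro-$p$ groups
\cite{BK2}. In \cite{BK1} they identify the main obstacle to a general theory:
it is not known which soluble groups are finitely presented, even among
nilpotent-by-abelian groups. Up to finite index, that class contains every
soluble linear group. In this paper we prove that the problem has no effective
solution, in either the discrete or the pro-$p$ setting.

Let $G$ be a finitely generated group with a nilpotent normal subgroup $N$ such
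that $Q=G/N$ is abelian. Two conditions are necessary for $G$ to be finitely
presented:
\begin{itemize}
\item[(H1)] the metabelian group $G/N'$ is finitely presented;
\item[(H2)] $H_2(N,\Z)$ is a finitely generated $\Z Q$-module.
\end{itemize}
Bieri and Strebel \cite{BS} proved the necessity of (H1) and gave a criterion
for it to hold. Abels \cite{Abels2} showed that for soluble $S$-arithmetic
groups over number fields the corresponding two conditions on the weights of
Lie algebra homology are necessary and sufficient, so that finite
presentability becomes a question of linear algebra. For pro-$p$ groups, King
\cite{King} showed that the analogue of (H2) is sufficient by itself. One might
therefore expect (H1) and (H2) to give a criterion in general, and expect that
criterion to be checkable for matrix groups. We shall see that both
expectations fail.

Our first result translates functional equations into matrix groups. Let $k$
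be $\Z$ or $\F_p$ and put
$$
u=1+t,\qquad v=1+t+t^2,\qquad R=k[t,u^{-1},v^{-1}]\subset k[[t]].
$$
A \emph{substitution system} $D$ is a list of $r$ equations in unknowns
$f_1,\dots,f_m$, each of which sets equal to zero a finite sum of terms
$\pm t^bf_\mu(t^a)$ with integers $a\ge1$ and $b\ge0$. We require every
unknown to occur in some term. If there are $T$ terms altogether, the
\emph{size} of $D$ is $r+2T+1$. For $\Lambda=R$ or $k[[t]]$ we write
$\Sol(D,\Lambda)$ for the additive group of solutions in $\Lambda^m$.

\begin{propA}
From a substitution system $D$ of size $n$ one can compute a finite set
$\mathcal X(D)$ of upper triangular $n\times n$ matrices over $\Z[t]$, with
diagonal entries congruent to $1$ modulo $t$, such that the following hold.

\noindent{\rm(i)} The subgroup $G$ of $\GL_n(k[[t]])$ generated by
$\mathcal X(D)$ is finitely presented if $\Sol(D,R)$ is finitely generated.
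Otherwise $H_2(G,\Z)$ is not finitely generated.

\noindent{\rm(ii)} For $k=\F_p$, the closure $\overline G$ of $G$ is a finitely
presented pro-$p$ group if $\Sol(D,\F_p[[t]])$ is finite. Otherwise
$H_2(\overline G,\Z_p)$ is not finitely generated.

Both groups are (nilpotent of class at most $3$)-by-abelian and have derived
length at most $3$.
\end{propA}

Substitution systems are rich enough to simulate any computation.

\begin{propA}
For every recursively enumerable set $W\subseteq\mathbb N$ there are recursive
sequences $(D_e)$ and $(D'_e)$ of substitution systems, each of constant size,
such that for every choice of $k$,
$$
\Sol(D_e,R)\cong\begin{cases}k[t]& e\in W,\\ 0& e\notin W,\end{cases}
\qquad
\Sol(D'_e,k[[t]])\cong\begin{cases}0& e\in W,\\ k[[t]]& e\notin W.\end{cases}
$$
\end{propA}

Together these give our main result.

\begin{thmA}
There are an integer $n$ and recursive sequences $(\mathcal X_e)$ and
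$(\mathcal X'_e)$ of finite sets of upper triangular $n\times n$ matrices over
$\Z[t]$ with the following properties.

\noindent{\rm(i)} Let $\K$ be any field and let $t\in\K$ be transcendental over
the prime field. The set of $e$ for which $\mathcal X_e$ generates a finitely
presented subgroup of $\GL_n(\K)$ is not recursively enumerable.

\noindent{\rm(ii)} For every prime $p$, the closed subgroup of
$\GL_n(\F_p[[t]])$ generated by $\mathcal X'_e$ is a pro-$p$ group, and the set
of $e$ for which it is finitely presented is not recursive.

All of these groups are (nilpotent of class at most $3$)-by-abelian and have
derived length at most $3$.
\end{thmA}

Part (i) excludes more than an algorithm. It shows that finite presentability
of soluble linear groups cannot be characterised by the existence of a finite,
checkable certificate, even over the global field $\F_p(t)$. The criterion of
Bieri and Strebel is of exactly that kind: when it holds, it is witnessed by
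finitely many elements of a group ring (cf.\ \cite{Jay}). So the passage from
derived length $2$ to derived length $3$ changes the nature of the problem.

The construction also has a consequence for the membership problem, which
Kopytov \cite{Kopytov} solved for soluble matrix groups over number fields.

\begin{corA}
Let $\K$ be $\F_p(t)$ or $\Q(t)$. For some $n$ there is a finitely presented
group $G$ of upper triangular matrices in $\GL_n(\K)$ such that no algorithm
decides whether a given unitriangular matrix belongs to $G$.
\end{corA}

When a group in Theorem C(i) is not finitely presented, the reason is that
(H2) fails. This leaves open whether (H1) and (H2) form a criterion, albeit an
ineffective one. In Section \ref{s:example} we show that they do not.

\begin{thmA}
For every odd prime $p$ there is a finitely generated group $G=N\rtimes\Z^4$ of
upper triangular matrices in $\GL_{12}(\F_{p^7}(t_1,t_2))$, with $N$ nilpotent
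of class $2$, that satisfies {\rm(H1)} and {\rm(H2)} and has finitely presented
pro-$p$ completion, but is not finitely presented.
\end{thmA}

Several of our ingredients are classical. For linear groups that contain free
subgroups, the undecidability of membership and of finite presentability comes
from fibre products in $F_2\times F_2$ \cite{Mihailova,Grunewald}. The idea of
factoring a triangular group by a badly behaved central subgroup goes back to
Hall \cite{Hall}, and Abels \cite{Abels1} found the first finitely presented
group to which it applies. Lemma \ref{l:abels} is an instance of the extension
of Abels's example to other rings, due to Strebel and Santos Rego (see
\cite{SR}); we include a proof. The ring $R$ is a variant of Baumslag's
\cite{Baumslag} and appears in an example of King discussed in \cite{BK2}.
Kharlampovich \cite{Kh} was the first to simulate register machines in soluble
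groups, but her group has unsolvable word problem and so is not linear. We
encode machines by piecewise linear maps as Conway did \cite{Conway}, and such
maps by functional equations as in \cite{BM}. What makes Theorem C possible is
that the solutions of these equations form the kernel of a \emph{linear
representation} of a power of Abels's group.

We prove nothing about matrix groups over number fields or about
abelian-by-polycyclic groups, and we do not know whether class $3$ can be
replaced by class $2$ in Theorem C.

\section{Preliminaries}

\subsection{Finite presentations and homology}\label{s:hom}

We write $[g,h]=ghg^{-1}h^{-1}$, so that
$$
[gg',h]=g[g',h]g^{-1}[g,h],\qquad [g,hh']=[g,h]\,h[g,h']h^{-1}.
$$
The terms of the lower central series are denoted by $\gamma_i$. If $G$ is
finitely generated and $G/L$ is finitely presented, then $L$ is the normal
closure of a finite set. For any normal subgroup $L$ of $G$ there is an exact
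sequence of integral homology groups
\begin{equation}\label{five}
H_2(G)\to H_2(G/L)\to L/[L,G]\to H_1(G),
\end{equation}
and likewise for pro-$p$ groups with coefficients in $\Z_p$. In particular, if
$L$ is central and lies in $G'$, then $H_2(G/L)$ maps onto $L$.

Suppose that $G$ is finitely presented and $Q=G/N$ is abelian. Then $H_2(N)$ is
a subquotient of the module of $2$-chains in the $Q$-cover of a classifying
space with finite $2$-skeleton. Since $\Z Q$ is Noetherian, $H_2(N)$ is a
finitely generated $\Z Q$-module.

\subsection{The ring $R$}

The polynomials $u$ and $v$ are coprime, so they generate a subgroup
$Q_0\cong\Z^2$ of $R^\times$. Since $t=u-1$, the additive group of $R$ is
generated by $Q_0$.

We use the following part of the theorem of Bieri and Strebel \cite{BS}. Let
$Q$ be a finitely generated abelian group and $M$ a finitely generated
$\Z Q$-module. Suppose that for each non-zero homomorphism
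$\chi\colon Q\to\mathbb R$ there is an element of $\Z Q$ that acts as the
identity on $M$ and whose support lies in $\{\chi>0\}$ or in $\{\chi<0\}$. Then
$M\rtimes Q$ is finitely presented.

\begin{lemma}\label{l:BS}
If $M$ is a finitely generated $R$-module, then $M\rtimes Q_0$ is finitely
presented.
\end{lemma}

\begin{proof}
The element $1-u+u^2-v$ of $\Z Q_0$ annihilates $M$. The convex hull of its
support is a triangle with vertices $1,u^2,v$, and the coefficients at the
vertices are $\pm1$. A triangle has no parallel sides, so one of $\pm\chi$
attains its minimum on it at a single vertex. Dividing by the term at that
vertex gives an annihilator $1-\lambda$ with $\lambda$ as required.
\end{proof}

\begin{lemma}\label{l:poly}
If $f$, $f(t^5)$ and $f(t^7)$ all lie in $R$, then $f\in k[t]$.
\end{lemma}

\begin{proof}
Every finite pole of an element of $R$ is a sixth root of unity. Choose
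$\ell\in\{5,7\}$ different from the characteristic of $k$. If $f$ has a pole at
$\omega$, then $f(t^\ell)$ has a pole at each of the $\ell$ distinct $\ell$-th
roots of $\omega$. The ratio of two of these has order $\ell$, so they are not
all sixth roots of unity. Thus $f$ is a polynomial, and its coefficients lie in
$k$ because $R\subset k[[t]]$.
\end{proof}

\subsection{Register machines}\label{s:machines}

A register machine has finitely many registers, each holding a non-negative
integer, and a finite set $S$ of states that includes an initial state $s_0$
and a halting state $s_h$. Each state $s\ne s_h$ carries an instruction of one
of two types:
\begin{itemize}
\item[(a)] add $1$ to a specified register and pass to a state $s'$;
\item[(b)] if a specified register is non-zero, subtract $1$ from it and pass
to a state $s'$; otherwise pass to a state $s''$.
\end{itemize}
For every recursively enumerable set $W$ there is a machine which, started in
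state $s_0$ with $e$ in its first register and $0$ in the others, reaches $s_h$
if and only if $e\in W$; see \cite[Chapters 11 and 14]{Minsky}.

\subsection{Triangles of groups}\label{s:triangles}

Let $N_{12},N_{23},N_{31}$ be finite groups, where $N_{ij}$ is generated by
subgroups $X_i$ and $X_j$ that intersect trivially. Let $\Gamma$ be the
quotient of $N_{12}*N_{23}*N_{31}$ that identifies the two copies of each
$X_i$. We need the following case of a theorem of Gersten and Stallings
\cite{Stallings}. If every non-trivial element in the kernel of each map
$X_i*X_j\to N_{ij}$ has syllable length at least $6$, then every finite
subgroup of $\Gamma$ is conjugate into one of the $N_{ij}$. (The hypothesis
says that each angle of the triangle is at most $\pi/3$.)

\section{Proof of Proposition A}

Let $A$ be the group of matrices
$$
\begin{pmatrix}1&*&*&*\\0&d_2&*&*\\0&0&d_3&*\\0&0&0&1\end{pmatrix},
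\qquad d_2,d_3\in Q_0,\quad *\in R.
$$
Let $Q\cong Q_0\times Q_0$ be its diagonal subgroup. We write $x_{ij}(a)$ for
the elementary matrices and put $X_{ij}=x_{ij}(R)$. The group $X_{14}$ is
central and lies in $A'$. The group $Q$ acts on $X_{ij}$ by multiplication
through a homomorphism $\omega_{ij}\colon Q\to Q_0$, namely
$$
\omega_{12}=d_2^{-1},\quad\omega_{23}=d_2d_3^{-1},\quad\omega_{34}=d_3,\quad
\omega_{13}=d_3^{-1},\quad\omega_{24}=d_2 .
$$
So $A$ is generated by $x_{12}(1),x_{23}(1),x_{34}(1)$ and the four diagonal
matrices with $(d_2,d_3)=(u,1),(v,1),(1,u),(1,v)$. We call these the standard
generators. The unitriangular subgroup of $A$ is metabelian and nilpotent of
class $3$.

\begin{lemma}\label{l:abels}
The group $A$ is finitely presented.
\end{lemma}

\begin{proof}
For each of the five indices $ij\ne14$ we have
$X_{ij}\rtimes Q\cong(R\rtimes Q_0)\times\Z^2$, and this group is finitely
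presented by Lemma \ref{l:BS}. Amalgamate the five groups over $Q$. There are
ten pairs of indices. For the eight pairs other than $\{12,24\}$ and
$\{13,34\}$, impose one relation each: two of them are
$$
[x_{12}(1),x_{23}(1)]=x_{13}(1),\qquad [x_{23}(1),x_{34}(1)]=x_{24}(1),
$$
and the remaining six are $[x_{ij}(1),x_{i'j'}(1)]=1$. The resulting group
$\wt A$ is finitely presented and maps onto $A$. We show that this map is
injective. All calculations take place in $\wt A$.

For each of the eight pairs, $(\omega_{ij},\omega_{i'j'})\colon Q\to Q_0\times
Q_0$ is an isomorphism. Conjugating by $Q$, and recalling that $Q_0$ spans $R$,
we see that $X_{ij}$ and $X_{i'j'}$ commute for each of the six pairs. We also
see that
\begin{equation}\label{steinberg}
[x_{12}(a),x_{23}(b)]=x_{13}(ab),\qquad[x_{23}(a),x_{34}(b)]=x_{24}(ab)
\end{equation}
for $a,b\in Q_0$. Now $X_{13}$ commutes with $X_{12}$ and $X_{23}$, and $X_{24}$
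commutes with $X_{23}$ and $X_{34}$. So the commutators in (\ref{steinberg})
are bi-additive, and (\ref{steinberg}) holds for all $a,b\in R$.

Put $z(a,c)=[x_{13}(a),x_{34}(c)]$. This element commutes with $X_{12}$ and
$X_{24}$, because $X_{13}$ and $X_{34}$ do. Conjugating
$x_{24}(bc)=[x_{23}(b),x_{34}(c)]$ by $x_{12}(a)$ gives
$$
[x_{13}(ab)x_{23}(b),\,x_{34}(c)]=x_{24}(bc)\,z(ab,c),
$$
and therefore
\begin{equation}\label{corner}
[x_{12}(a),x_{24}(bc)]=z(ab,c)\qquad(a,b,c\in R).
\end{equation}
It follows that $z(a,c)=[x_{12}(a),x_{24}(c)]=z(ac,1)$. We denote this element
by $z(ac)$. By (\ref{corner}) it commutes with $X_{13}$ and $X_{34}$, because
$X_{12}$ and $X_{24}$ do. Conjugation by $x_{23}(b)$ sends $z(a)$ to
$[x_{13}(a),x_{24}(b)x_{34}(1)]=z(a)$, and conjugation by an element of $Q$
sends it to $z(ad_3^{-1},d_3)=z(a)$. Thus $z(a)$ is central, and hence additive
in $a$.

Every element of $\wt A$ can now be collected into the form
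$$
z(a_1)\,x_{13}(a_2)\,x_{24}(a_3)\,x_{12}(a_4)\,x_{23}(a_5)\,x_{34}(a_6)\,q,
\qquad a_i\in R,\ q\in Q.
$$
Such a product maps to the identity matrix only if $q=1$ and all $a_i=0$.
\end{proof}

For $k=\F_p$, let $\overline A$ be the closure of $A$ in $\GL_4(\F_p[[t]])$. It
is a pro-$p$ group, and its unitriangular subgroup consists of all
unitriangular matrices over $\F_p[[t]]$.

\begin{lemma}\label{l:prop}
The group $\overline A$ is the pro-$p$ completion of $A$. In particular, it is
a finitely presented pro-$p$ group.
\end{lemma}

\begin{proof}
We first check that the map $\Z_p^2\to1+t\F_p[[t]]$,
$(\alpha,\beta)\mapsto u^\alpha v^\beta$, is injective. The target is
torsion-free, so a non-trivial kernel would contain a pair $(\alpha,\beta)$ not
divisible by $p$. Taking logarithmic derivatives and clearing denominators
gives
$$
\alpha(1+t+t^2)+\beta(1+3t+2t^2)=0\quad\text{in }\F_p[t].
$$
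The coefficients of $1$ and $t^2$ show that $p$ divides $\alpha$ and $\beta$, a
contradiction. By compactness, for each power $q$ of $p$ there is $l\ge q$ such
that $Q_0\cap(1+t^l\F_p[[t]])\subseteq Q_0^q$.

Let $M$ be a normal subgroup of index $q$ in $A$. Then $M\supseteq Q^q$. Since
$u^q-1=t^q$, taking commutators with $Q^q$ shows that $M$ contains
$x_{ij}(t^qR)$ for $ij\ne14$. Commutators of $x_{13}(t^qR)$ with $x_{34}(1)$
then give $x_{14}(t^qR)$. As $R\cap t^q\F_p[[t]]=t^qR$, the subgroup $M$
contains every element of $A$ that is congruent to the identity modulo $t^l$.
So the topology induced on $A$ by $\overline A$ is its pro-$p$ topology.
\end{proof}

Now let $D$ be a substitution system with $r$ equations, $m$ unknowns and $T$
terms. We regard $D$ as the additive map $k[[t]]^m\to k[[t]]^r$ given by the
left-hand sides of its equations. Number the terms, and suppose that the
$\nu$-th term is $c_\nu f_{\mu(\nu)}(t^{a_\nu})$, where $c_\nu=\pm t^{b_\nu}$,
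and that it occurs in equation $i(\nu)$.

Write an element $g$ of $A$ or $\overline A$ in block form as
$$
g=\begin{pmatrix}1&\rho&z\\0&M&\kappa\\0&0&1\end{pmatrix},
$$
where $M$ is a $2\times2$ matrix. Multiplication is given by
\begin{equation}\label{mult}
(\rho,M,\kappa,z)(\rho',M',\kappa',z')
=(\rho M'+\rho',\ MM',\ M\kappa'+\kappa,\ z+z'+\rho\kappa').
\end{equation}
Given $\mathbf g=(g_1,\dots,g_m)$, let $(\rho_\nu,M_\nu,\kappa_\nu,z_\nu)$ be
the blocks of the matrix obtained from $g_{\mu(\nu)}$ by the substitution
$t\mapsto t^{a_\nu}$. Define a matrix of size $n=r+2T+1$ by
$$
\Phi_D(\mathbf g)=
\begin{pmatrix}I_r&\boldsymbol\rho&\mathbf z\\0&\mathbf M&\boldsymbol\kappa\\
0&0&1\end{pmatrix}.
$$
Here $\mathbf M=\diag(M_1,\dots,M_T)$, and $\boldsymbol\kappa$ is the column
obtained by stacking $\kappa_1,\dots,\kappa_T$. The $\nu$-th pair of columns of
$\boldsymbol\rho$ has $c_\nu\rho_\nu$ in row $i(\nu)$ and zeros elsewhere. The
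$i$-th entry of $\mathbf z$ is $\sum_{i(\nu)=i}c_\nu z_\nu$; in other words,
$\mathbf z$ is the image under $D$ of the $m$ corner entries of $\mathbf g$.

\begin{lemma}\label{l:rep}
The map $\Phi_D$ is a homomorphism from $A^m$, or a continuous homomorphism
from $\overline A{}^m$, to the upper triangular subgroup of $\GL_n(k[[t]])$. The
matrix $\Phi_D(\mathbf g)$ has $\boldsymbol\rho=0$, $\mathbf M=I$ and
$\boldsymbol\kappa=0$ if and only if
$\mathbf g=(x_{14}(f_1),\dots,x_{14}(f_m))$ for some $f_1,\dots,f_m$, and then
$\mathbf z=D(f_1,\dots,f_m)$.
\end{lemma}

\begin{proof}
Each substitution $t\mapsto t^a$ is a continuous injective ring endomorphism of
$k[[t]]$. So the blocks with index $\nu$ multiply according to (\ref{mult}).
The $i$-th entry of $\boldsymbol\rho\boldsymbol\kappa'$ is
$\sum_{i(\nu)=i}c_\nu\rho_\nu\kappa'_\nu$, and it follows that the bold blocks
also multiply according to (\ref{mult}). For the second assertion, note that
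$c_\nu\ne0$ and that every $\mu$ is equal to some $\mu(\nu)$.
\end{proof}

\noindent\emph{Proof of Proposition A.}
Let $\mathcal X(D)$ be the image under $\Phi_D$ of the standard generators of
the $m$ factors of $A^m$. These are matrices over $\Z[t]$ that do not depend on
$k$, and their diagonal entries are $1$, $u(t^a)$ or $v(t^a)$. By Lemma
\ref{l:rep},
$$
G\cong A^m/\Sol(D,R),\qquad \overline G\cong\overline A{}^m/\Sol(D,\F_p[[t]]).
$$
In each case the solutions are identified with a subgroup of the product of the
corners, so they form a central subgroup contained in the commutator subgroup.
If that subgroup is finitely generated, the quotient is finitely presented by
Lemma \ref{l:abels} or Lemma \ref{l:prop}. Otherwise the second homology of the
quotient is not finitely generated, by (\ref{five}). Finally,
$\Sol(D,\F_p[[t]])$ has exponent dividing $p$, so it is topologically finitely
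generated only if it is finite.\qed

\section{Proof of Proposition B}

Fix a register machine for $W$, as in Section \ref{s:machines}. Assign distinct
primes to its registers, with $2$ assigned to the first, and choose one further
prime $\tau$, which will count the steps. Let $P$ be the product of all these
primes.

A \emph{configuration} is a pair $(s,x)$, where $s\in S$ and $x$ is a positive
integer. The exponent in $x$ of the prime attached to a register is the content
of that register. A configuration with $s=s_h$ has no successor. Otherwise, let
$\pi$ be the prime of the register named in the instruction at $s$. The
successor of $(s,x)$ is
$$
\begin{cases}
(s',\tau\pi x)&\text{for an instruction of type (a)},\\
(s',\tau x/\pi)&\text{for an instruction of type (b), if }\pi\mid x,\\
(s'',\tau x)&\text{for an instruction of type (b), if }\pi\nmid x.
\end{cases}
$$
Write $x=i+Pj$ with $1\le i\le P$ and $j\ge0$. The case that applies depends
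only on $s$ and $i$. Hence there are a state $\sigma(s,i)$ and positive
integers $a(s,i)$ and $b(s,i)$ such that the successor of $(s,i+Pj)$ is
$$
\bigl(\sigma(s,i),\ b(s,i)+a(s,i)j\bigr)\qquad\text{for all }j\ge0.
$$

For fixed $e$, let $O_j$ be the set consisting of
$c_j=(s_0,2^e(1+Pj))$ and its iterated successors. Passing to a successor
raises the exponent of $\tau$ by one, so no configuration is visited twice. It
does not change the largest divisor of $x$ prime to $P$, which is $1+Pj$ on
$O_j$, so the sets $O_j$ are pairwise disjoint. In every $c_j$ the registers
hold $e,0,\dots,0$. Thus if $e\in W$, every $O_j$ is finite and contains a
configuration with state $s_h$. If $e\notin W$, every $O_j$ is infinite and
contains no such configuration.

We introduce an unknown $g$ and unknowns $h_{s,i}$ for $s\in S$ and
$1\le i\le P$. For each $s\in S$ we impose the equation
\begin{equation}\label{flow}
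\sum_{i=1}^Pt^ih_{s,i}(t^P)
-\sum_{\sigma(y,i)=s}t^{b(y,i)}h_{y,i}(t^{a(y,i)})
-\delta_{s,s_0}\,t^{2^e}g(t^{2^eP})=0,
\end{equation}
where the second sum is over the pairs $(y,i)$ with $y\in S\setminus\{s_h\}$
and $\sigma(y,i)=s$. A family of power series $(h_{s,i})$ is the same thing as
a function $w$ from configurations to $k$: we let $w(s,i+Pj)$ be the
coefficient of $t^j$ in $h_{s,i}$. Note that all the $h_{s,i}$ are polynomials
if and only if $w$ has finite support.

\begin{lemma}\label{l:flow}
For each $g=\sum_jg_jt^j\in k[[t]]$ the equations {\rm(\ref{flow})} have
exactly one solution $(h_{s,i})$ in power series. The corresponding function
$w$ is equal to $g_j$ on $O_j$ for each $j$, and is zero elsewhere.
\end{lemma}

\begin{proof}
Comparing coefficients of $t^x$ in the equation for $s$, we see that
(\ref{flow}) says the following. For each configuration $c=(s,x)$,
$$
w(c)=\sum_{c'\to c}w(c')+
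\begin{cases}g_j&\text{if }c=c_j,\\0&\text{if $c$ is not one of the $c_j$,}
\end{cases}
$$
where the sum is over the finitely many $c'$ whose successor is $c$. The
exponent of $\tau$ in each such $c'$ is smaller than it is in $c$. So these
equations determine $w$, by induction on that exponent. The function described
in the statement satisfies them. Indeed, the $c_j$ have no predecessors, every
other element of $O_j$ has exactly one predecessor in $\bigcup_lO_l$ and this
lies in $O_j$, and a configuration outside $\bigcup_lO_l$ has no predecessor in
$\bigcup_lO_l$.
\end{proof}

\noindent\emph{Proof of Proposition B.}
Let $D_e$ consist of the equations (\ref{flow}) together with the equations
\begin{equation}\label{force}
h_{s,i}(t^5)-h'_{s,i}(t)=0,\qquad h_{s,i}(t^7)-h''_{s,i}(t)=0
\end{equation}
in new unknowns $h'_{s,i}$ and $h''_{s,i}$. By Lemma \ref{l:poly}, in any
solution over $R$ all the $h_{s,i}$ are polynomials. By Lemma \ref{l:flow}, the
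solution is determined by $g$, and $g_j\ne0$ only if $O_j$ is finite. So the
only solution is zero if $e\notin W$. If $e\in W$, then $w$ has finite support
exactly when $g$ is a polynomial, and each polynomial $g$ extends uniquely to a
solution over $R$. Thus $\Sol(D_e,R)\cong k[t]$ in this case.

Let $D'_e$ consist of the equations (\ref{flow}) together with
$h_{s_h,i}=0$ for $1\le i\le P$. By Lemma \ref{l:flow}, the extra equations say
that $g_j=0$ whenever $O_j$ contains a configuration with state $s_h$. They
force $g=0$ if $e\in W$, and they impose no condition if $e\notin W$.

In both systems only the term involving $g$ depends on $e$. So the sequences
are recursive and have constant size.\qed

\section{Proof of Theorem C and Corollary D}

\noindent\textbf{Proof of Theorem C.}
Choose a set $W$ that is recursively enumerable but not recursive. Put
$\mathcal X_e=\mathcal X(D_e)$ and $\mathcal X'_e=\mathcal X(D'_e)$, adding an
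identity block to one family so that the sizes agree.

In (i), let $k$ be the image of $\Z$ in $\K$. Since $t$ is transcendental, the
group generated by $\mathcal X_e$ in $\GL_n(\K)$ is isomorphic to the group it
generates in $\GL_n(k[[t]])$. By Propositions A and B, this group is finitely
presented if and only if $e\notin W$. The complement of $W$ is not recursively
enumerable.

In (ii), Propositions A and B show that the closed subgroup generated by
$\mathcal X'_e$ is finitely presented if and only if $e\in W$.\qed

\medskip
The proof gives a little more. Each group in (i) is either isomorphic to the
fixed finitely presented group $A^m$, or is a central quotient of $A^m$ whose
second homology is not finitely generated. In particular, type $\mathrm{FP}_2$
is undecidable too. On the other hand, the theorems of \cite{BK1} and
\cite{BK2}, applied to $A^m$ and $\overline A{}^m$, give a single bound for the
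first Betti numbers of all finite index subgroups of all the groups in either
family.

\medskip
\noindent\textbf{Proof of Corollary D.}
Take $W$ as above. Let $D$ be the system obtained from $D_e$ by deleting the
unknown $g$ and the term that contains it. This system does not depend on $e$.
By Lemma \ref{l:flow} we have $\Sol(D,R)=0$, so the group $G$ generated by
$\mathcal X(D)$ is finitely presented.

Let $Z_e$ be the unitriangular matrix whose only non-zero entry off the
diagonal is $t^{2^e}$, placed in the last column and in the row of the equation
(\ref{flow}) for $s_0$. By Lemma \ref{l:rep}, $Z_e\in G$ if and only if $D_e$
has a solution over $R$ with $g=1$. This happens if and only if $e\in W$.\qed

\section{An example satisfying (H1) and (H2)}\label{s:example}

In this section we prove Theorem E. The group $N$ will be generated by three
abelian subgroups, and we shall compare it with the group defined by the
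relations that involve only two of them at a time. The Jacobi identity implies
that the two groups have the same nilpotent quotients, which gives (H2).
Non-positive curvature implies that no finite set of further relations makes
them equal.

\subsection{A twisted multiplication}

Let $p$ be odd, let $k=\F_p$ and let $F=\F_{p^7}$. Tensor products are over
$\F_p$. Fix a non-square $c\in F$ and consider the $\F_p$-bilinear map
$$
\beta\colon F\times F\to F,\qquad\beta(x,y)=xy-c\,x^{p^3}y^{p^4}.
$$
This is one of Albert's twisted multiplications \cite{Albert}.

\begin{lemma}\label{l:beta}
{\rm(i)} If $x,y\ne0$ then $\beta(x,y)\ne0$. In particular $\beta$ is
surjective.

\noindent{\rm(ii)} Let $M$ be an $\F_p$-vector space and let
$\lambda_1,\lambda_2,\lambda_3\colon F\times F\to M$ be bilinear maps such that
\begin{equation}\label{jacobi}
\lambda_3(\beta(x,y),z)+\lambda_1(\beta(y,z),x)+\lambda_2(\beta(z,x),y)=0
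\end{equation}
for all $x,y,z\in F$. Then $\lambda_1=\lambda_2=\lambda_3=0$.
\end{lemma}

\begin{proof}
(i) If $\beta(x,y)=0$ then $c=x^{1-p^3}y^{1-p^4}$, which is a square.

(ii) Extend scalars to $F$. We identify $F\otimes F$ with $F^{\Z/7}$ so that
$x\in F$ has coordinates $x_m=x^{p^m}$, and we write $e_m$ for the standard
basis. Then $\beta(x,y)_m=x_my_m-c_mx_{m+3}y_{m+4}$. So
$$
\beta(e_m,e_m)=e_m,\qquad\beta(e_{m+3},e_{m+4})=-c_me_m\ne0,
$$
and $\beta(e_i,e_j)=0$ unless $j-i\in\{0,1\}$. Putting
$(x,y,z)=(e_m,e_m,e_l)$ in (\ref{jacobi}) shows that $\lambda_3(e_m,e_l)=0$
unless $l-m\in\{6,0,1\}$. Putting $(x,y,z)=(e_{m+3},e_{m+4},e_l)$ shows that
$\lambda_3(e_m,e_l)=0$ unless $l-m\in\{2,3,4,5\}$. Hence $\lambda_3=0$, and the
other two maps vanish by cyclic symmetry.
\end{proof}

\subsection{Two groups attached to a vector space}

From now on $ij$ ranges over $12,23,31$. For an $\F_p$-vector space $E$, let
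$X_1,X_2,X_3$ be copies of $F\otimes E$ and let $W_{12},W_{23},W_{31}$ be
copies of $F\otimes E\otimes E$. Extend $\beta$ to maps
$X_i\times X_j\to W_{ij}$ by
$\beta(x\otimes a,y\otimes b)=\beta(x,y)\otimes a\otimes b$. Let $N(E)$ be the
set $\prod X_i\times\prod W_{ij}$ with the multiplication
$$
(x_i,w_{ij})(x'_i,w'_{ij})=\bigl(x_i+x'_i,\ w_{ij}+w'_{ij}+\beta(x_i,x'_j)\bigr).
$$
For $E\ne0$ this group is nilpotent of class $2$. Its commutator subgroup is
$\prod W_{ij}$, and $[x_i,x_j]=\beta(x_i,x_j)$. The subgroup generated by $X_i$
and $X_j$ is $N_{ij}=X_iX_jW_{ij}$.

Let $\wt N(E)$ be the quotient of $N_{12}*N_{23}*N_{31}$ that identifies the
two copies of each $X_i$. There is a natural epimorphism $\wt N(E)\to N(E)$. A
linear surjection $E\to E'$ induces compatible epimorphisms
$N(E)\to N(E')$ and $\wt N(E)\to\wt N(E')$.

\begin{lemma}\label{l:gamma}
The kernel of $\wt N(E)\to N(E)$ is
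$\gamma_3(\wt N(E))=\gamma_4(\wt N(E))$.
\end{lemma}

\begin{proof}
Modulo $\gamma_3$ the $W_{ij}$ are central, so every element is a product
$x_1x_2x_3w_{12}w_{23}w_{31}$. Hence the kernel is $\gamma_3$.

The $\F_p$-space $M=\gamma_3/\gamma_4$ is spanned by the commutators $[w,x]$
with $w\in W_{ij}$ and $x\in X_l$, and these are bilinear in $w$ and $x$. They
vanish if $l\in\{i,j\}$. For the third value of $l$, fix $a_1,a_2,a_3\in E$ and
define
$$
\lambda_l(w,z)=[w\otimes a_i\otimes a_j,\ z\otimes a_l]\in M\qquad(w,z\in F).
$$
The Jacobi identity in the graded Lie ring of $\wt N(E)$ is (\ref{jacobi}). So
$M=0$ by Lemma \ref{l:beta}(ii).
\end{proof}

\begin{lemma}\label{l:infinite}
The group $\Gamma=\wt N(\F_p)$ is infinite.
\end{lemma}

\begin{proof}
A shortest non-trivial element in the kernel of $X_i*X_j\to N_{ij}$ is
cyclically reduced, so it has even length. The length is not $2$, since
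$X_i\cap X_j=1$. If it were $4$, then passing to the abelianisation would show
that the element is a commutator of non-trivial elements of $X_i$ and $X_j$,
contrary to Lemma \ref{l:beta}(i). By Section \ref{s:triangles}, every finite
subgroup of $\Gamma$ therefore has order at most $|N_{ij}|=p^{21}$. But
$\Gamma$ maps onto $N(\F_p)$, which has order $p^{42}$.
\end{proof}

\subsection{The group $G$}

Take $E=R$, and write $N=N(R)$ and $\wt N=\wt N(R)$. Let
$$
Q=\{(d_1,d_2,d_3)\in Q_0^3\mid d_1d_2d_3=1\}\cong\Z^4
$$
act on $X_i$ by $1\otimes d_i$ and on $W_{ij}$ by $1\otimes d_i\otimes d_j$. We
define
$$
G=N\rtimes Q,\qquad\wt G=\wt N\rtimes Q.
$$
For each $ij$, the map $(d_i,d_j)\colon Q\to Q_0\times Q_0$ is an isomorphism.

\begin{lemma}\label{l:cover}
The group $\wt G$ is finitely presented.
\end{lemma}

\begin{proof}
The group $\wt G$ is obtained by gluing the three groups $N_{ij}\rtimes Q$
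along the finitely generated subgroups $X_i\rtimes Q$. By symmetry, it is
enough to show that $N_{12}\rtimes Q$ is finitely presented. Write
$Q=Q_1\times Q_2$, where $Q_1\cong Q_0$ centralises $X_2$ and $Q_2\cong Q_0$
centralises $X_1$. By Lemma \ref{l:BS}, the group
$$
(X_1*X_2)\rtimes Q=(X_1\rtimes Q)*_Q(X_2\rtimes Q)
$$
is finitely presented. We shall add finitely many relations to it, all of which
hold in $N_{12}\rtimes Q$.

Let $B_i$ be a basis of the finite subspace $F\otimes1$ of $X_i$. Its
$Q_i$-translates generate $X_i$. Each $y\in B_2$ is centralised by $Q_1$. So
there is a homomorphism from $(X_1*X_1)\rtimes Q_1$ to our group that is the
identity on $Q_1$ and sends the two free factors to $X_1$ and $yX_1y^{-1}$.
Since $(X_1\oplus X_1)\rtimes Q_1$ is finitely presented by Lemma \ref{l:BS},
finitely many relations suffice to make $X_1$ commute with $yX_1y^{-1}$. Impose
these for every $y\in B_2$. In the same way, make $X_2$ commute with
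$xX_2x^{-1}$ for every $x\in B_1$.

Conjugating by $Q$, we find that $[x,y]$ commutes with both $X_1$ and $X_2$
whenever $x$ is a translate of an element of $B_1$ and $y$ is a translate of an
element of $B_2$. So the image of $X_1*X_2$ is now nilpotent of class at most
$2$, and its commutator subgroup is a quotient of the $Q$-module
$$
X_1\otimes X_2=(F\otimes F)\otimes R\otimes R .
$$
The kernel of the map $X_1\otimes X_2\to W_{12}$ is generated as a $Q$-module
by the finite set $\ker(\beta\colon F\otimes F\to F)\otimes1\otimes1$. After
killing this set we obtain $N_{12}\rtimes Q$.
\end{proof}

\noindent\textbf{Proof of Theorem E.}
Let $L$ be the kernel of $\wt G\to G$. By Lemma \ref{l:gamma},
$L=\gamma_3(\wt N)=[L,\wt N]$.

Each $W_{ij}$ is a finitely generated $\Z Q$-module, and $G/N'$ is obtained
from $\wt G$ by killing the $W_{ij}$. So (H1) holds. By (\ref{five}), the map
$H_2(\wt N)\to H_2(N)$ is onto. The $\Z Q$-module $H_2(\wt N)$ is finitely
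generated by Lemma \ref{l:cover} and Section \ref{s:hom}, so (H2) holds. The
subgroup $L$ has trivial image in every nilpotent quotient of $\wt G$. Hence
$G$ and $\wt G$ have the same pro-$p$ completion, which is therefore finitely
presented.

Next we check that $G$ is linear. It embeds in the product of its three
retracts $N_{ij}\rtimes Q$. Regard $X_i$, $X_j$ and $W_{ij}$ as subsets of
$F(t_1)$, $F(t_2)$ and $F(t_1,t_2)$ respectively, and let $\phi$ raise
coefficients to the $p$-th power. A faithful representation of
$N_{ij}\rtimes Q$ is given by
$$
(x_i,x_j,w)\mapsto
\begin{pmatrix}1&x_i&\phi^3(x_i)&w\\0&1&0&x_j\\0&0&1&-c\,\phi^4(x_j)\\
0&0&0&1\end{pmatrix},
\qquad
d\mapsto\diag\bigl(d_i(t_1),1,1,d_j(t_2)^{-1}\bigr).
$$

Finally, suppose that $G$ is finitely presented. Then $L$ is the normal closure
in $\wt G$ of a finite set $Y$, and so it is the normal closure in $\wt N$ of
the conjugates $dyd^{-1}$ with $d\in Q$ and $y\in Y$. Express each element of
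$Y$ as a word in elements of $X_1,X_2,X_3$. Let $\mathrm{ord}$ denote the
$u$-adic valuation on $R$, and choose $C$ so that all the letters of these
words lie in $F\otimes\{a\in R\mid\mathrm{ord}(a)\ge-C\}$.

Let $\varepsilon\colon R\to\F_p$ be the linear surjection that takes the
coefficient of $u^{-C-1}$ in the Laurent expansion in powers of $u$. It induces
epimorphisms $\wt N\to\Gamma$ and $N\to N(\F_p)$, which we also denote by
$\varepsilon$. Let $d\in Q$ and $y\in Y$. Since $d_1d_2d_3=1$, we have
$\mathrm{ord}(d_l)\ge0$ for some $l$. Then $\varepsilon$ kills every letter of
$dyd^{-1}$ that lies in $X_l$. Hence $\varepsilon(dyd^{-1})$ lies in the
subgroup $N_{ij}$ of $\Gamma$ belonging to the other two indices. That subgroup
maps injectively to $N(\F_p)$, where the image of $\varepsilon(dyd^{-1})$ is
trivial because $dyd^{-1}\in L$. So $\varepsilon(dyd^{-1})=1$.

It follows that $\varepsilon(L)=1$. Thus $\Gamma$ is a quotient of $N$, so it
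is nilpotent. Being generated by finitely many elements of finite order, it is
finite. This contradicts Lemma \ref{l:infinite}.\qed

\end{document}
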